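\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}
\renewcommand{\epsilon}{\varepsilon}

\title{Sharp asymptotics of the boundary influence in the two-dimensional random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Ising model on $\Z^2$ in an i.i.d.\ centered Gaussian field, we prove that the averaged influence of the boundary of a box of radius $N$ on the central spin is asymptotic to $Ae^{-\gamma N}$, where $A,\gamma\in(0,\infty)$. This holds for every positive variance and every temperature, including zero.
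\end{abstract}

\section{Introduction}

Let $\{h_v:v\in\Z^2\}$ be independent centered Gaussian variables of variance $\epsilon^2>0$, with law $\P$ and expectation $\E$. Distances are measured in the $\ell_\infty$-norm $|\cdot|$. We write $B(x,r)$ for the box of radius $r$ around $x$, and $\Lambda_N=B(o,N)$ for the box around the origin. For finite $D\subset\Z^2$, the random field Ising model (RFIM) with plus or minus boundary condition has Hamiltonian
\[
H^{D,\pm}(\sigma)=-\sum_{u\sim v,\ u,v\in D}\sigma_u\sigma_v\mp\sum_{u\sim v,\ u\in D,\ v\notin D}\sigma_u-\sum_{u\in D}h_u\sigma_u,\qquad \sigma\in\{-1,1\}^D,
\]
where $\sim$ denotes nearest neighbors and each edge is counted once. At temperature $T=1/\beta>0$, the measure $\mu^{D,\pm}$ is proportional to $e^{-\beta H^{D,\pm}}$. At $T=0$ it is the point mass at the almost surely unique minimizer. The boundary influence is
\[
m_N=\tfrac12\,\E\big(\langle\sigma_o\rangle_{\mu^{\Lambda_N,+}}-\langle\sigma_o\rangle_{\mu^{\Lambda_N,-}}\big).
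\]

\begin{theorem}\label{thm-main}
For all $\epsilon>0$ and $T\in[0,\infty)$ there are $A,\gamma,c\in(0,\infty)$, depending on $(\epsilon,T)$, such that
\[
m_N=Ae^{-\gamma N}\Big(1+O\big(e^{-c(\log N)^{1/5}}\big)\Big)\qquad\text{as }N\to\infty .
\]
\end{theorem}

Imry and Ma \cite{IM} predicted that $m_N\to0$ however weak the disorder, and Aizenman and Wehr \cite{AW} proved it. Rates were obtained by Chatterjee \cite{Ch} and by Aizenman and Peled \cite{AP}. Ding and Xia \cite[Theorem 1.1]{DX} then showed that for all $\epsilon>0$ and $T\in[0,\infty)$ there is $c>0$ with
\begin{equation}\label{eq-DX}
m_N\le c^{-1}e^{-cN}\qquad\text{for all }N\ge1 .
\end{equation}
A concurrent proof is due to Aizenman, Harel and Peled \cite{AHP}. Later work \cite{DW,BN,DHX} studies how the associated length scales diverge as $\epsilon\to0$. For fixed $(\epsilon,T)$, the known upper and lower bounds on $m_N$ differ by a factor exponential in $N$, and we know of no earlier proof that $N^{-1}\log m_N$ converges for all parameters. Theorem~\ref{thm-main}, whose proof takes \eqref{eq-DX} as an input, closes this gap and shows that there is no polynomial correction. We obtain no formula for $\gamma$, and we do not expect the error term to be optimal.

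Without disorder, such asymptotics belong to the Ornstein--Zernike theory of Campanino, Ioffe and Velenik \cite{CI,CIV}, from which we borrow skeletons and cone points. The existence of a decay rate for mixing percolation models is treated by Ott \cite{Ott}. In the RFIM, averaging over the field destroys the Markov property, and the average is dominated by atypical fields along a path to the boundary. We do not construct a renewal structure. Instead we take two independent samples, with their fields, and exchange their right halves at a common bottleneck. This shows that $\log m_N$ is almost affine on each dyadic scale. The argument is close in spirit to Doeblin's coupling and to Kesten's use of patterns in ratio limit theorems \cite{Ke}. We also use the disagreement representation of \cite{AHP}, and the observation of \cite{MOS,Al} that a one-dimensional boundary cannot carry long-range dependence.

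Section~\ref{sec-pos} proves Theorem~\ref{thm-main} for $T>0$. Section~\ref{sec-zero} gives the replacements needed at $T=0$, where thermal fluctuations are not available.

\section{Sharp asymptotics at positive temperatures}\label{sec-pos}

Constants $C,c>0$ may depend on $(\epsilon,T)$. The scales $N,K,\ell$ are large, and we omit integer parts where they do not matter. We write $V^g$ for the $g$-neighborhood of $V$, and call two sets \emph{separated} if their distance is at least $2$. A \emph{rectangle} is a product of two integer intervals, possibly unbounded.

\subsection{Outline of the proof}

Let $\phi_D$ be the joint law of independent $\sigma\sim\mu^{D,+}$, $\sigma'\sim\mu^{D,-}$ and Bernoulli variables $(\omega_e)$ of parameter $1-e^{-4\beta}$ indexed by the edges. Outside $D$ we set $(\sigma,\sigma')=(+,-)$. An edge $e$ is \emph{open} if $\omega_e=1$ and $(\sigma,\sigma')=(+,-)$ at both its ends, and $\lr$ denotes connection by an open path. Given $\sigma+\sigma'$, the configuration $(\sigma-\sigma')/2$ is a zero-field Ising model at inverse temperature $2\beta$ on the set where the two copies disagree. The Edwards--Sokal coupling therefore gives, as in \cite{AHP},
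\[
m_N=\nu_{\Lambda_N}(o\lr\Lambda_N^c),\qquad\text{where }\nu_D=\P\otimes\phi_D .
\]
The open edges are increasing in $(\sigma,-\sigma',\omega)$. Hence $\phi_D$ satisfies the FKG inequality and is stochastically decreasing in $D$. For infinite $D$ we define it as the monotone limit. Suppose that $U_1,\dots,U_k\subset D$ are pairwise separated, and that $A_i$ depends only on the field in $U_i$ and, increasingly, on the edges with an end in $U_i$. Comparison with $\phi_{U_1\cup\dots\cup U_k}$ gives
\begin{equation}\label{eq-prod}
\nu_D(A_1\cap\dots\cap A_k)\le\prod_i\nu_{U_i}(A_i).
\end{equation}

We work mostly in the half-plane $H_N=\{x:x_1\le N\}$, and put $p_N=\nu_{H_N}(o\lr H_N^c)\le m_N$. Forcing a straight path to be open shows that $p_N\ge e^{-CN}$. We will see in Lemma~\ref{lem-rate} that $\gamma=-\lim N^{-1}\log p_N$ exists in $(0,\infty)$. The two main steps are as follows.

\begin{prop}\label{prop-switch}
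For $a,b\in[N,3N]$ and $0\le k\le N/8$ we have $p_{a+k}\,p_b\le e^{\kappa_N}p_a\,p_{b+k}$, where $\kappa_N=Ce^{-c(\log N)^{1/5}}$.
\end{prop}

\begin{prop}\label{prop-box}
We have $m_N=4p_N(1+O(e^{-\sqrt N}))$.
\end{prop}

Put $F(n)=\log p_n+\gamma n$, so that $F(n)=o(n)$.

\begin{lemma}\label{lem-elem}
If the inequality of Proposition~\ref{prop-switch} holds for some non-increasing sequence $\kappa_N$, then $|F(N+k)-F(N)|\le2\kappa_N$ for $0\le k\le N/8$.
\end{lemma}

\begin{proof}
By the symmetry between $a$ and $b$, we have $|F(a+k)-F(a)-F(b+k)+F(b)|\le\kappa_N$. So $u_j=F(2^j(N+k))-F(2^jN)$ satisfies $|u_{j+1}-2u_j|\le2\kappa_N$. Since $2^{-j}u_j\to0$, it follows that $|u_0|\le2\kappa_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Sum Lemma~\ref{lem-elem} over the scales $(9/8)^jN$. This shows that $F(N)$ converges to a finite limit, with error $O(e^{-c(\log N)^{1/5}})$. Now apply Proposition~\ref{prop-box}.
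\end{proof}

To prove Proposition~\ref{prop-switch}, we show that a cluster conditioned to reach $H_N^c$ is confined to a double cone when seen from most of its columns. At such a column a local change creates a \emph{gate}, across which the weight of the configuration almost factorizes. Two independent samples are then likely to have a gate in common, and we swap them at the first one.

\subsection{Mixing estimates}

For a rectangle $R$ with $x\in R\subset B(x,r)$, let $\mathrm{Arm}(x,r,R)$ be the event that an open path in $R$ joins $x$ to a site at distance $r$ from $x$.

\begin{lemma}\label{lem-wall}
Uniformly in $R$, we have $\nu_R(\mathrm{Arm}(x,r,R))\le Ce^{-cr}$.
\end{lemma}

\begin{proof}
Let $\psi(r)$ be the maximum of this probability. Mark a long path at its successive last exits from boxes of radius $2r+1$. By \eqref{eq-prod}, $\psi(r')\le(Cr\psi(r))^{\lfloor r'/(2r+2)\rfloor-1}$. So it suffices to show that $r\psi(r)\to0$.

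Let $s=\sqrt r$ and $d(y)=\mathrm{dist}(y,R^c)$, and follow the arm up to distance $r/2$. By \eqref{eq-DX}, the probability that this part contains a site with $d(y)>s$ is at most $Cr^2e^{-cs}$. Suppose that it does not. By symmetry we may assume that it meets $r/2$ consecutive columns. Among these, fix $cs$ columns which are $3s$ apart and farther than $s$ from the vertical sides of $R$. For each of them, the following event $E$ occurs: some site $y$ of the column has $d(y)\le s$ and $y\lr B(y,d(y)-1)^c$. Let $U$ be the $s$-neighborhood of the column in $R$. By \eqref{eq-prod}, it is enough to prove $\nu_U(E)\le1-c$.

Each value $d(y)\le s$ is taken at most twice in the column. So for a large constant $j_0$, the sites with $d(y)>j_0$ contribute at most $2\sum_{j\ge j_0}m_j\le1/2$. With probability at least $c$, the variables $\omega_e$ vanish on all edges at the remaining sites, and conditioning on this only removes connections.
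\end{proof}

Let $U$ be a finite set or a rectangle, let $V\subset U$ be finite, and let $B\subset U^c$. Define
\[
\mathsf t(V,B,U)=-\log\phi_{U\setminus V}\big(\text{no open path with interior in $U\setminus V$ joins $V$ to $B$}\big).
\]
This depends only on the field in $U\setminus V$.

\begin{lemma}\label{lem-ratio}
Consider two boundary conditions for the pair $(\sigma,\sigma')$ in $U$ which differ only on $B$. The expectations they give to a non-negative function of $\omega$ and of the spins in $V$ differ by a factor of at most $e^{4\mathsf t(V,B,U)}$.
\end{lemma}

\begin{proof}
Let $U$ be finite. For one copy, let $Z(\zeta,\tau)$ be the partition function with spins $\zeta$ on $V$ and $\tau$ on $B$. By FKG, $\log(Z(\zeta,\tau)/Z(\zeta,-))$ is increasing in $\zeta$, and its oscillation is at most
\[
t=\log\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)} .
\]
By the Edwards--Sokal coupling (see \cite[Section 4.1]{AHP}), $e^{-t}$ is the probability that $V$ and $B$ are not joined, for two copies which equal $(+,-)$ on $V\cup B$ and share the rest of the boundary condition. Monotonicity gives $t\le\mathsf t(V,B,U)$. So changing $\tau$ changes the law of each copy on $V$ by a factor of at most $e^{2\mathsf t}$.

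For infinite $U$, truncate it and add the new boundary to $B$. By Lemma~\ref{lem-wall}, the probability that $V$ is joined to the new boundary tends to zero almost surely, so we can pass to the limit.
\end{proof}

From now on $g=\lceil K^{9/10}\rceil$. For $J\subset\{x_1=n\}$, let $E_J$ be the event that $o$ is joined within $H_n$ to a site $y\in J$ for which the edge $\{y,y+e_1\}$ is open.

\begin{lemma}\label{lem-transfer}
For $o\in V\subset\Lambda_K\cap H_n$ and $J\subset V\cap\{x_1=n\}$,
\[
\nu_{V^g}(o\lr J\text{ in }V)\le K^{Cg}\,\nu_{H_n}(E_J)+e^{-K^{3/2}} .
\]
\end{lemma}

\begin{proof}
Let $r=\lceil K^{1/10}\rceil$ and $\rho_x=\phi_{B(x,r)}(x\lr B(x,r)^c)$. For $1\le i\le g/4r$, let $\Gamma_i$ be the set of sites at distance $3ri$ from $V$. Suppose that $\sum_{x\in\Gamma_i}\rho_x>g$. As $|\Gamma_i|\le CK^2$, at least $g/2$ of its sites have $\rho_x>K^{-2}$, and $cg/r^2$ of these have disjoint boxes. This has probability at most $(CK^4m_r)^{cg/r^2}\le e^{-cg/r}$. The sums are independent for different $i$. Hence
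\begin{equation}\label{eq-cut}
\P\Big(\min_i\sum_{x\in\Gamma_i}\rho_x>g\Big)\le e^{-cg^2/r^2}\le e^{-K^{3/2}} .
\end{equation}
A path from $V$ to $(V^g)^c$ meets every $\Gamma_i$, and $\rho_x\le1-e^{-16\beta}$. So outside the event in \eqref{eq-cut}, FKG gives $\mathsf t(V,(V^g)^c,V^g)\le Cg$. By Lemma~\ref{lem-ratio} we may then replace $\phi_{V^g}$ by $\phi_{\Z^2}$ at a cost $e^{Cg}$. The latter measure is dominated by $\phi_{H_n}$, and opening the last edge costs a constant.
\end{proof}

\subsection{The geometry of a long cluster}

Let $D$ be $\Lambda_N$ or $H_N$, and let $\Q_D$ be $\nu_D$ conditioned on $\{o\lr D^c\}$. Let $\C$ be the open cluster of $o$ within $D$, regarded as a graph together with its open edges to $D^c$. It is finite by Lemma~\ref{lem-wall}.

Put $L=K+3g$. The \emph{skeleton} $x^0,\dots,x^M$ of an open self-avoiding path from $o$ to $D^c$ is defined as follows. Set $x^0=o$. If $B(x^i,L)\subset D$, let $x^{i+1}$ be the site following the last visit to $B(x^i,L-1)$. Otherwise set $M=i$. Then $|x^{i+1}-x^i|=L$ and $ML\ge N-L$.

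For $i<M$, the site $x^i$ is joined to distance $K$ within $V_i=B(x^i,K)\setminus\bigcup_{j<i}B(x^j,L-1)$. The sets $V_i^g\subset B(x^i,L)$ are pairwise separated. Apply Lemma~\ref{lem-transfer} to the four sides of $B(x^i,K)$, and use \eqref{eq-prod}. For a fixed sequence $(x^i)$ we obtain
\begin{equation}\label{eq-skel}
\nu_D\big((x^i)\text{ is a skeleton},\ A_1\cap\dots\cap A_k\big)\le(K^{Cg}p_K)^M\prod_j\nu_{U_j}(A_j),
\end{equation}
whenever $A_j,U_j$ are as in \eqref{eq-prod} and the $U_j$ are separated from all the boxes $B(x^i,L)$.

\begin{lemma}\label{lem-rate}
The limit $\gamma=-\lim N^{-1}\log p_N$ exists and lies in $(0,\infty)$.
\end{lemma}

\begin{proof}
There are at most $(8L)^M$ skeletons with $M$ steps, so $p_N\le\sum_{M\ge N/L-1}(K^{Cg}p_K)^M$. Let $N\to\infty$ and then $K\to\infty$. This gives $\limsup N^{-1}\log p_N\le\liminf K^{-1}\log p_K$. The limit is finite because $p_N\ge e^{-CN}$, and nonzero by \eqref{eq-DX}.
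\end{proof}

Define $\delta(K)=K^{-1/20}+\sup_{n\ge K}|F(n)|/n$, which decreases to zero. For $x\in D$, let $\theta^\pm(x,r)$ be the maximum of $\phi_R(\mathrm{Arm}(x,r,R))$ over rectangles $R$ with
\[
x\in R\subset B(x,r)\cap D\cap\{y:\pm(y_1-x_1)\ge0\}.
\]
Call $(x,r)$ \emph{bad} if $x$ is joined within $D$ to distance $r$, or if one of $\theta^\pm(x,r)$ exceeds $e^{-c_0r}$. By Lemma~\ref{lem-wall} and a union bound over $R$, we can fix $c_0>0$ so that this event has $\nu_{B(x,r)\cap D}$-probability at most $e^{-c_0r}$ for large $r$.

A \emph{defect} of a skeleton is a bad pair $(x,r)$ such that $r\ge L$, the box $B(x,r)$ is separated from all the $B(x^j,L)$, and $|x-x^i|\le100r$ for some $i$. We say that it \emph{spoils} every such $i$.

\begin{lemma}\label{lem-LD}
Let $K\le\sqrt N$ and $\delta=\delta(K)$. With $\Q_D$-probability at least $1-e^{-\delta N}$, every skeleton has the following properties:
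\begin{enumerate}
\item[(i)] $ML\le(1+C\delta)N$;
\item[(ii)] every family of defects with pairwise separated boxes has $\sum r\le C\delta N$;
\item[(iii)] every site of $\C$ is within distance $C\delta N$ of the skeleton.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $8LK^{Cg}p_K\le e^{-(\gamma-C\delta)L}$, and the conditioning event has probability at least $p_N\ge e^{-(\gamma+\delta)N}$. Summing \eqref{eq-skel} over long skeletons gives (i).

For (ii), fix a skeleton. The sum of $\prod e^{-c_0r}$ over possible families with $\sum r>C_1\delta N$ is at most
\[
e^{-c_0C_1\delta N/2}\exp\Big((M+1)\sum_{r\ge L}Cr^2e^{-c_0r/2}\Big)\le e^{-c_0C_1\delta N/2}\,e^{M+1}.
\]
Insert this in \eqref{eq-skel}, sum over skeletons, and take $C_1$ large. Finally, if $x\in\C$ is at distance $d\ge4L$ from the skeleton, then $(x,d/2)$ is a defect. So (ii) implies (iii).
\end{proof}

Until Section~\ref{sec-box} the domain is a half-plane. With $r_j=\lfloor|j|/20\rfloor$, consider the condition
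\begin{equation}\label{eq-theta}
\theta^+(z+2e_1+je_2,r_j)\le e^{-c_0r_j}\quad\text{and}\quad\theta^-(z-2e_1+je_2,r_j)\le e^{-c_0r_j}.
\end{equation}
A site $z\in\C$ is \emph{$\ell$-regular} if \eqref{eq-theta} holds for all $|j|\ge\ell$, and $|x_2-z_2|\le3|x_1-z_1|+\ell$ for all $x\in\C$. A level $n\in[0,N-2]$ is \emph{$\ell$-good} if every $z\in\C$ with $z_1=n$ is $\ell$-regular.

\begin{lemma}\label{lem-good}
On the event of Lemma~\ref{lem-LD}, all but $C\delta N$ levels are $1000L$-good.
\end{lemma}

\begin{proof}
Fix a skeleton. Call $i$ \emph{straight} if $(x^j_1-x^i_1)/(j-i)\ge L/2$ for all $j\ne i$. The non-negative numbers $L-(x_1^{j+1}-x_1^j)$ sum to at most $C\delta N$, by (i). By the one-dimensional maximal inequality, at most $C\delta N/L$ indices are not straight.

Choose a defect for each spoiled straight index. Going through these in order of decreasing radius, select a subfamily with separated boxes. Each spoiled straight $x^i$ is within $103r$ of $x$ for some selected $(x,r)$. The first coordinates of straight points are at least $L/2$ apart. So by (ii), at most $C\delta N/L$ straight indices are spoiled. Therefore all but $C\delta N$ levels $n$ satisfy $|n-x^i_1|\le L$ for some straight unspoiled $i$. Fix such $n$ and $i$.

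The skeleton lies in the double cone $\{y:|y_2-x^i_2|\le2|y_1-x^i_1|\}$. Moreover,
\begin{equation}\label{eq-near}
\text{every $x\in\C$ with $d=|x-x^i|\ge100L$ is within $d/20$ of the skeleton,}
\end{equation}
since otherwise $(x,\lceil d/100\rceil)$ would spoil $i$. Such an $x$ therefore satisfies $|x_2-x^i_2|\le3|x_1-x_1^i|$. Hence any $z\in\C$ with $z_1=n$ has $|z-x^i|<100L$, and the cone condition at $z$ follows.

For $|j|\ge1000L$, the box $B(z\pm2e_1+je_2,r_j+L+1)$ misses the cone of slope $2$, and its center is within $100r_j$ of $x^i$. A failure of \eqref{eq-theta} would thus spoil $i$.
\end{proof}

\subsection{Gates}

Let $S_z=z+\{-1,0,1\}\times[-2\ell,2\ell]$ and $I_z=\{z-e_1,z,z+e_1\}$.

\begin{definition}
For $R\le\infty$, a site $z$ is an \emph{$(\ell,R)$-gate} if the following hold:
\begin{enumerate}
\item[(G1)] \eqref{eq-theta} holds for $\ell\le|j|\le R$, and $|x_2-z_2|\le4|x_1-z_1|+\ell$ for all $x\in\C$ with $|x_1-z_1|\le R$;
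\item[(G2)] the sites of $\C$ in the three columns $|x_1-z_1|\le1$ are exactly those of $I_z$;
\item[(G3)] $h\ge\ell$ on $S_z$.
\end{enumerate}
\end{definition}

An $(\ell,R)$-gate on an $R$-good level is an $(\ell,\infty)$-gate. In this subsection, events are sets of pairs $(h,\C)$ for which $\C$ has an edge to the complement of the half-plane. The points $z^1,\dots,z^k$ have increasing first coordinates in $[100\ell,N-100\ell]$, at least $100\ell$ apart.

\begin{lemma}\label{lem-create}
Suppose that each $z^i$ is $\ell/10$-regular on an event $\mathcal A$. Then there is an event $\mathcal A'$, on which each $z^i$ is an $(\ell,\infty)$-gate, such that $\nu_{H_N}(\mathcal A')\ge e^{-Ck\ell^4}\nu_{H_N}(\mathcal A)$. Each element of $\mathcal A'$ arises from an element of $\mathcal A$ by changing the field within distance $2\ell$, and the cluster within distance $\ell/6+1$, of the points $z^i$.
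\end{lemma}

\begin{proof}
We treat the points one at a time. Let $z=z^i$, $Q=B(z,\ell/6)$ and $Q'=Q\cup S_z$. Condition on the fields and spins outside $Q'$, and on $\omega_e$ for the edges with no end in $Q'$. If $\mathcal A$ is still possible, fix one cluster which it allows. By regularity, the edges by which this cluster leaves $Q$ avoid the three middle columns.

Now require that $h\in[\ell,\ell+1]$ on $Q'$, and that the spins are $(+,+)$ on $S_z\setminus I_z$ and $(+,-)$ on the rest of $Q'$. Require also that $\omega=1$ on the edges inside $Q$ and on the edges by which the fixed cluster leaves $Q$, and that $\omega=0$ on the other edges touching $Q'$. The cluster is then unchanged outside $Q$, and (G2) and (G3) hold.

Whatever the field on $Q'$, the law of the outside spins is within a factor $e^{C|Q'|}$ of their law when $Q'$ is deleted. So the conditional law of the field on $Q'$ has density at least $e^{-C|Q'|}$ with respect to $\P$. As $|Q'|\le C\ell^2$, our requirements have conditional probability at least $e^{-C\ell^4}$.

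It remains to check (G1) after all the changes. Each new site of the cluster is within $\ell/6$ of an old one, and $\ell/10+5\ell/6\le\ell$. This gives the cone condition. The rectangles in \eqref{eq-theta} lie in
\[
\{y:\ |y_1-z_1|\ge2,\ |y_2-z_2|\ge0.95\ell,\ |y_2-z_2|>4|y_1-z_1|\},
\]
where no field was changed.
\end{proof}

We use two operations on configurations with $(\ell,\infty)$-gates at given levels.
\begin{itemize}
\item \emph{Swap.} Take two configurations, in possibly different half-planes, with gates $z$ and $z'$. Exchange everything (field, cluster and boundary) in $\{x_1>z_1\}$ and $\{x_1>z'_1\}$, translating by $\pm(z'-z)$.
\item \emph{Fold.} Take a configuration with gates $z^1,\dots,z^k$. For $i=k,\dots,1$, reflect everything in $\{x_1>z^i_1\}$ in the horizontal line through $z^i$.
\end{itemize}

\begin{lemma}\label{lem-swap}
For given levels, both operations are injective. The image of an event has at least $\exp(-Cke^{-c\ell})$ times its measure. For the swap, $k=1$ and we use the product of the two measures $\nu$.
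\end{lemma}

\begin{proof}
By (G2), the image determines the cutting points, and repeating the operation undoes it. For fixed clusters, both operations preserve the law of the fields. So it suffices to compare the quenched weights $\phi_{H_N}(\C=\mathsf C)$.

Removing the three columns at each gate leaves slabs $U_0,\dots,U_k$. Let $V_i$ be the set of sites of $U_i$ within distance $1$ of $\mathsf C$. Let $B_i$ be the part of the removed columns which is adjacent to $U_i$ and lies outside $S=\bigcup_jS_{z^j}$. By (G1), the boxes in \eqref{eq-theta} with $|j|>2\ell$ miss $V_i$. So an open path from $B_i$ to $V_i$ contains one of the arms controlled by \eqref{eq-theta}. This gives $\mathsf t(V_i,B_i,U_i)\le Ce^{-c\ell}$.

Turning a spin of $S$ from minus to plus multiplies the weight by at least $e^{2\beta(\ell-4)}$. Outside the sets $I_{z^j}$, doing so does not change $\C$. Thus, up to a factor $\exp(O(ke^{-c\ell}))$, we may require the spins there to be $(+,+)$. Next we turn $\sigma'$ to plus on each $I_z$, and compensate by the factor
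\[
\exp\Big(-2\beta\Big(\sum_{v\in I_z}h_v+6+\sigma'_{z-2e_1}+\sigma'_{z+2e_1}\Big)\Big).
\]
The event that both copies are plus on all of $S$ has probability $\exp(O(ke^{-c\ell}))$. Given the spins on the removed columns, the slabs are independent. By Lemma~\ref{lem-ratio}, the spins on $B_i$ may be replaced by plus. We conclude that
\[
\phi_{H_N}(\C=\mathsf C)=\exp(O(ke^{-c\ell}))\,\prod_{j=1}^k\Big(c_\beta\prod_{v\in I_{z^j}}e^{-2\beta h_v}\Big)\prod_{i=0}^kw_i .
\]
Here $c_\beta$ is a constant. The factor $w_i$ depends only on the field and the piece of $\mathsf C$ in $U_i$, and is invariant under translations and reflections in horizontal lines. The quantities $\mathsf t(V_i,B_i,U_i)$ have the same invariance. So the formula also applies to the image, with the same collection of factors.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-switch}}\label{sec-switch}

Take independent samples from $\Q_{H_{a+k}}$ and $\Q_{H_b}$. We say that $n\in[N/4,N/2]$ is \emph{jointly} good (or carries a \emph{joint} gate) if this holds at level $n+k$ of the first sample and at level $n$ of the second. Swapping at a joint gate produces configurations in $H_{b+k}$ and $H_a$.

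\medskip\noindent{\bf Step 1: a constant factor.}
Let $\ell$ be a large constant. By Lemma~\ref{lem-good}, some deterministic $n$ is jointly $\ell/10$-good with probability at least $1/2$. Split this event according to the lowest sites of the clusters on the two levels, and apply Lemma~\ref{lem-create} to each sample. Different sites give disjoint events, by (G2). Lemma~\ref{lem-swap} now yields $p_{a+k}p_b\le Cp_ap_{b+k}$. By Lemma~\ref{lem-elem} we get $|F(N)|\le C\log N$, and hence
\begin{equation}\label{eq-delta}
\delta(K)\le CK^{-1/20}.
\end{equation}

\noindent{\bf Step 2: a joint gate exists.}
Now let $\ell=(\log N)^{1/5}$, $R=\sqrt N$ and $q=N^{1/100}$. Apply Lemma~\ref{lem-good} twice, with $K$ a large constant and with $K=R/2000$, and use \eqref{eq-delta}. With probability at least $1-e^{-\sqrt N}$, at least $9/10$ of the $n\in[N/4,N/2]$ are jointly $\ell/10$-good, and all but a fraction $CN^{-1/40}$ are jointly $R$-good.

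Choose $q$ \emph{candidates} independently and uniformly in $[N/4,N/2]$. By averaging, there is a deterministic choice, with gaps larger than $3R$, for which the following event $\mathcal G$ has probability at least $1-N^{-c}$: all candidates are jointly $R$-good, and at least half of them are jointly $\ell/10$-good.

Let $\mathcal B\subset\mathcal G$ be the event that no candidate carries a joint $(\ell,R)$-gate. For each candidate $n$, apply Lemma~\ref{lem-create} as in Step 1 to the part of $\mathcal B$ on which $n$ is jointly $\ell/10$-good. Whether a level carries an $(\ell,R)$-gate depends only on $(h,\C)$ within horizontal distance $R$. So on the resulting event, $n$ is the only candidate with a joint gate. These events are therefore disjoint, and the probability of $\mathcal B$ is at most $2e^{C\ell^4}/q\le N^{-c}$.

\medskip\noindent{\bf Step 3: swapping.}
On $\mathcal G\setminus\mathcal B$, swap at the first candidate carrying a joint $(\ell,R)$-gate. It is jointly $R$-good, so Lemma~\ref{lem-swap} applies. Each condition in (G1)--(G3) concerns only one side of the cut, so this candidate still carries a joint gate afterwards. The earlier candidates are unaffected. Thus the image determines the candidate used, and the whole map is injective. Hence
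\[
(1-2N^{-c})\exp(-Ce^{-c\ell})\,p_{a+k}p_b\le p_ap_{b+k},
\]
which proves the proposition. \qed

\subsection{Proof of Proposition~\ref{prop-box}}\label{sec-box}

We first show that the cluster avoids the diagonal directions.

\begin{lemma}\label{lem-diag}
There is $\delta_0>0$ such that $\Q_{H_N}(\max_{x\in\C}|x_2|\ge(1-\delta_0)N)\le Ce^{-cN}$.
\end{lemma}

\begin{proof}
Fix a large constant $K$, and let $\ell=10^4L$. By symmetry it suffices to consider the event $\mathcal E$ that the conclusion of Lemma~\ref{lem-LD} holds and $\C$ reaches height $(1-\delta_0)N$. On $\mathcal E$, (i) and (iii) show that the numbers $L-(x_2^{j+1}-x_2^j)$ sum to at most $C(\delta+\delta_0)N$. So the maximal inequality applies to the second coordinate as well. If $\delta$ and $\delta_0$ are small, then at least $0.9N$ levels are within $L$ of $x^i_1$ for an unspoiled $i$ which is straight in both coordinates.

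Such a level is $\ell/10$-good. By \eqref{eq-near}, if $x\in\C$ has $d=|x-x^i|\ge100L$, then the two coordinates of $x-x^i$ have the same sign and absolute value at least $0.4d$. It follows that every $z\in\C$ on this level satisfies
\begin{equation}\label{eq-rise}
\pm(x_2-z_2)\ge|x_1-z_1|/4-\ell/10\qquad\text{for all $x\in\C$ with }\pm(x_1-z_1)\ge0 .
\end{equation}
Call an $\ell/10$-good level with this property \emph{rising}.

Divide $[0,N]$ into $2k$ windows of length $W$ and a remainder shorter than $2W$, where $W\gg\ell$ is a constant. On $\mathcal E$, at least $k$ windows each contain $W/4$ rising levels at distance at least $100\ell$ from their ends. So there are at least $(W/4)^k$ ways to choose $k$ such levels in distinct windows. For each choice, create gates at these levels and fold. By Lemmas~\ref{lem-create} and~\ref{lem-swap}, this loses a factor of at most $C_\ell^k$, where $C_\ell$ does not depend on $W$.

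By \eqref{eq-rise}, the folded cluster has alternately a peak and a valley in the chosen windows. More precisely, its highest (respectively lowest) sites in such a window are within horizontal distance $\ell$ of the chosen level. So a given image arises from at most $4^k(2\ell+1)^k$ choices of levels. All images satisfy $o\lr H_N^c$. Therefore
\[
(W/4)^k\,\nu_{H_N}(\mathcal E)\le\big(4(2\ell+1)C_\ell\big)^kp_N ,
\]
and it remains to take $W$ large.
\end{proof}

Fix a small $\delta_1\le\delta_0/3$. Let $V'=\{x\in\Lambda_N:|x_2|\le(1-\delta_1)N,\ x_1\ge-N/2\}$. Let $\mathcal A$ be the event that the sites of $\C$ lie in $V'$ and that $\C$ has an edge to $H_N^c$. We use Lemma~\ref{lem-LD} with $K=\sqrt N$. If the skeleton ends near $\{x_1=N\}$, then (i) and (iii) give
\begin{equation}\label{eq-lip}
x_1\ge-o(N)\quad\text{and}\quad|x_2-y_2|\le|x_1-y_1|+o(N)\qquad\text{for all }x,y\in\C .
\end{equation}
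Together with Lemma~\ref{lem-diag}, this shows that $\Q_{H_N}(\mathcal A)=1-O(e^{-\sqrt N})$.

In $\Lambda_N$, suppose that \eqref{eq-lip} holds, that $\C$ reaches $x_1=N-o(N)$, and that some site of $\C$ has $|x_2|>(1-\delta_1)N$. Stop an open path from $o$ when it first reaches level $n=(1-\delta_1)N$. By \eqref{eq-lip}, it stays in $\Lambda_{(1-\delta_1/2)N}\cap H_n$ and ends at a site with $|x_2|\ge(1-3\delta_1)N$. By Lemma~\ref{lem-transfer} at scale $N$ and Lemma~\ref{lem-diag}, such a path exists with $\nu_{\Lambda_N}$-probability at most $e^{o(N)-cn}p_n$. This is at most $e^{-c'N}m_N$ if $\delta_1$ is small. Hence the four rotations of $\mathcal A$, which are disjoint, have total $\Q_{\Lambda_N}$-probability $1-O(e^{-\sqrt N})$.

Finally we compare the probabilities of $\mathcal A$ in the two domains. Let $V=\Lambda_N\cap(V')^{\delta_1N/2}$ and $B=H_N\setminus\Lambda_N$. By Lemma~\ref{lem-wall}, the event $\{\mathsf t(V,B,\Lambda_N)>e^{-cN}\}$ has probability at most $e^{-cN}$ for a small $c$. It depends only on the field in $\Lambda_N\setminus V$. So by \eqref{eq-skel}, its intersection with $\mathcal A$ has probability at most $e^{-cN+o(N)}p_N$ in either domain. On its complement, Lemma~\ref{lem-ratio} gives $\phi_{\Lambda_N}(\mathcal A)=(1+O(e^{-cN}))\phi_{H_N}(\mathcal A)$. The proposition follows. \qed

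\section{Sharp asymptotics at zero temperature}\label{sec-zero}

Let $T=0$. Now $\sigma\ge\sigma'$ are the two ground states, $\omega\equiv1$, and $\phi_D$ is deterministic given $h$. Inequality \eqref{eq-prod} remains valid. Section~\ref{sec-pos} used positive temperature only in the bound $p_N\ge e^{-CN}$, in the last step of Lemma~\ref{lem-wall}, and in Lemmas~\ref{lem-ratio}, \ref{lem-transfer}, \ref{lem-create} and~\ref{lem-swap}. We replace these in turn. As we modify (G3), we also recheck the two places in Section~\ref{sec-switch} where other candidates must be unaffected.

\subsection{Flows and mixing estimates}

Let $\mathcal D_U\subset U$ be the set where the two ground states in $U$ disagree. We use two facts, ignoring null sets of fields.
\begin{enumerate}
\item[(Z1)] The ground state on $U\setminus\mathcal D_U$ is the same for all spins on the complement of this set. In particular, changing $h$ on $\mathcal D_U$ creates no new disagreement.
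\item[(Z2)] Let $X\subset U$ be finite, and suppose that the two ground states agree at all neighbors of $X$ in $U\setminus X$. For $v\in X$, let $b_v$ be the sum of the spins at these neighbors of $v$. Then $X\subset\mathcal D_U$ if and only if $h+b=\operatorname{div}f$ on $X$ for some flow $f$ with $|f|\le1$, defined on the edges within $X$ and from $X$ to $U^c$.
\end{enumerate}
Fact (Z1) follows from monotonicity. For (Z2), both constant configurations on $X$ are optimal exactly when, for each $Y\subset X$, the quantity $|\sum_{v\in Y}(h_v+b_v)|$ is at most the number of these edges leaving $Y$. The max-flow min-cut theorem turns this into the stated condition.

Consider a straight path from $o$ to $H_N^c$. Require $h>4$ at its neighbors, which pins them to plus, and apply (Z2). The map $f\mapsto\operatorname{div}f$ preserves volume here, so $p_N\ge e^{-CN}$.

In the last step of Lemma~\ref{lem-wall}, there is a fixed set $Y$ such that, with probability at least $c$, no site with $d(y)>j_0$ realizes $E$ and the disagreements among the other sites form $Y$. Replace the field on $Y$ by values above $4$. By (Z1), this shows that $\nu_U(E)\le1-c$.

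The quantity $\mathsf t(V,B,U)$ is now $0$ or $\infty$. Changing the spins on $B$ changes a ground state only on sets connected to $B$, which lie in $\mathcal D_{U\setminus V}\cup V$. So if $\mathsf t=0$, the ground state on $V$ does not change. This is Lemma~\ref{lem-ratio}.

\begin{proof}[Proof of Lemma~\ref{lem-transfer} for $T=0$]
Let $U=V^g$. By \eqref{eq-cut}, we may restrict to the event that some $\Gamma_i$ contains at most $g$ sites of $\mathcal D_U$. Put $\lambda=K^{-3}$. For given $\mathcal D_U$ and given spins on its complement, apply the map $h_v\mapsto h_v-\lambda(h_v+b_v)$ on $\mathcal D_U$. By (Z1) and (Z2) it preserves both ground states. It reduces measure by a factor of at most $2$, since $|\mathcal D_U|\le CK^2$ and $|h|\le4$ there. So, at the cost of this factor, we may assume that $\mathcal D_U$ carries a flow with $|f|\le1-\lambda$.

Let $X$ be the component of $o$ in $(\mathcal D_U\cap H_n)\setminus\Gamma_i$. It contains some $y\in J$, and is not adjacent to $U^c$. Set $h>4$ on $Y=\mathcal D_U\cap H_n\cap\Gamma_i$. Adjust the field at $y$ and at the at most $4g$ sites of $X$ adjacent to $Y$, so that $f$ remains admissible when the sites of $Y$ are treated as plus neighbors and the edge $\{y,y+e_1\}$ carries no flow. An error of $\lambda/5g$ in each adjustment is allowed, as it can be routed within $X$ to $y$ and out through that edge.

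Now consider the ground states in $H_n$. By (Z1), each neighbor of $X$ in $H_n\setminus Y$ has $\sigma$ at least, and $\sigma'$ at most, its old value. An old agreement site outside $H_n$ is accounted for by a flow $\pm1$ on the edge leading to it. So $X\subset\mathcal D_{H_n}$ by (Z2) and monotonicity, and $E_J$ occurs.

We changed at most $5g+1$ coordinates. There are at most $K^{Cg}$ choices for their positions. Given the other coordinates, the permitted new values have probability at least $K^{-Cg}$. This proves the lemma.
\end{proof}

\subsection{Gates}

If (G2) holds at $z$, then the flows through the two edges of $I_z$ are forced. They equal
\[
a^-_z=\sum_{v\in\C,\ v_1<z_1}(h_v+b_v),\qquad a^+_z=a^-_z+h_z+b_z .
\]
We replace (G3) by the following condition:
\begin{enumerate}
\item[(G3$'$)] $|h|>4$ on $S_z\setminus I_z$, \ $h_{z\pm e_2}>4$, \ and $|a^\pm_z|\le e^{-\ell}$.
\end{enumerate}

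\begin{proof}[Proof of Lemma~\ref{lem-create} for $T=0$]
Let $Q=B(z,\ell/6)$ as before, and let $Q'$ consist of $Q$, its nearest neighbors, and $S_z$. Fix the field outside $Q'$. The pair $(\sigma,\sigma')$ is then determined by its values on $Q'$. At the cost of a factor $3^{|Q'|}$, we restrict $\mathcal A$ to one value of this pair. Let $\Sigma$ be the set of values which $\sum_{v\in\C\cap Q'}(h_v+b_v)$ takes on the restricted event. That event has conditional probability at most $C|\Sigma|$, where $|\Sigma|$ denotes Lebesgue measure.

The new cluster is to meet $Q'$ in the connected set $X=(Q\setminus S_z)\cup I_z\cup(\C\cap Q'\setminus Q)$. Using fields of absolute value above $4$, pin the other sites of $Q$ to plus, and the other sites of $Q'$ to their old values of $\sigma$. By monotonicity, the neighbors of the cluster outside $Q'$ keep their spins.

For $s\in\Sigma$, take an old configuration with total $s$, together with a flow for it. Keep this flow on the edges with an end outside $Q'$, and put zero on the edges within $X$. This defines a field on $X$, again with total $s$. Add to it any vector of sum zero and $\ell_1$-norm at most $e^{-\ell}$, and route this vector within $X$. By (Z2), the cluster is the desired one, and (G2) and (G3$'$) hold. The fields so obtained are bounded on $X$, and have conditional probability at least $e^{-C\ell^3}|\Sigma|$. Condition (G1) is checked as before.

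The flow through every edge away from $Q'$ equals that of an element of $\mathcal A$ with the same outside field. So (G3$'$) is unaffected at all distant levels. This allows us to treat the points $z^i$ successively, and it is also what Step 2 of Section~\ref{sec-switch} requires.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-swap} for $T=0$]
Condition \eqref{eq-theta} now says that the arms do not occur, so $\mathsf t(V_i,B_i,U_i)=0$. The sites of $S_z\setminus I_z$ are pinned. Hence the neighbors of $\mathsf C$ in $U_i$ have spins which are determined by the field in $U_i$ and the adjacent pinned sites, whatever the spins on $\mathsf C$ and on $B_i$. These spins are carried along by both operations.

For a fold, the flow is carried along too. By (Z2), the folded field has the folded cluster, and the measure is preserved exactly.

For a swap, we also change the fields at the two gates, so that $a^-$ stays with the left part and $a^+$ goes with the right part. Since $b_z=2$, the new value at $z$ is $a^+_{z'}-a^-_z-2$, and symmetrically at $z'$. The flows then fit together, so the image has the swapped clusters. Repeating the operation undoes it. For given clusters and neighboring spins, the map permutes the coordinates consisting of $a^+_z$, $a^+_{z'}$ and the fields off the two gates. So it preserves volume. It changes $h_z$ and $h_{z'}$, which are close to $-2$, by $O(e^{-\ell})$. The Gaussian density thus changes by a factor $1+O(e^{-\ell})$.

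The flows to the left of the gates are unchanged. So earlier candidates keep their status, as Step 3 of Section~\ref{sec-switch} requires.
\end{proof}

The rest of Section~\ref{sec-pos} applies without change. This proves Propositions~\ref{prop-switch} and~\ref{prop-box}, and hence Theorem~\ref{thm-main}, for $T=0$.

\end{document}
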